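# One scalar control steers the Gross–Pitaevskii equation in arbitrarily small time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear Schrödinger equation on $\mathbb R^d$ with a single bilinear control $\alpha(t)V(x)$ is globally approximately controllable in the energy space, in any prescribed time. This holds for a generic bounded uniformly continuous $V$, and for a generic $V$ with a given Lipschitz bound. The same potentials work for every subquadratic trap and every energy-subcritical power nonlinearity of either sign. For linear and mass-subcritical equations we also prove controllability in $L^2$ for a generic Schwartz potential. The main tool is the identity for the physical work done by the control, which Hintermüller, Marahrens, Markowich and Sparber used in optimal control.

## 1. Introduction

Consider

$$
i\partial_t\psi=-\tfrac12\Delta\psi+U(x)\psi+\lambda|\psi|^{2\sigma}\psi+\alpha(t)V(x)\psi,\qquad x\in\mathbb R^d. \tag{1}
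$$

Throughout, $d\ge1$, $\lambda\in\mathbb R$ and $\sigma>0$, with $\sigma<2/(d-2)$ if $d\ge3$. The trap $U$ is smooth and real, and its derivatives of order at least two are bounded. The real potential $V$ is fixed. The only control is the real function $\alpha$.

We write $\|\cdot\|$ for the $L^2$ norm. The energy space $\Sigma$ has norm

$$\|f\|_\Sigma^2=\|f\|^2+\|\nabla f\|^2+\|xf\|^2 .$$

The question is whether every state can be steered close to every other state of the same mass.

### Previously known results

**One control, linear equation.** When $\lambda=0$ and the spectrum is discrete, Chambrion, Mason, Sigalotti and Boscain [12] gave sufficient conditions for approximate controllability in large time. Mason and Sigalotti [17] proved that these conditions are generic for the $L^\infty$ topology; see also Nersesyan [18]. The lack of a nonlinear counterpart is pointed out in [16, §1.1].

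In small time there are obstructions for particular potentials [2, 7]. The scalar-input small-time example of Boussaïd, Caponigro and Chambrion [8] replaces the Laplacian by $|\Delta|^s$ with $s>5/2$.

**One control, nonlinear equation.** The known results are local and one-dimensional: Beauchard–Laurent [4] and Beauchard–Lange–Teismann [3].

**Several controls.**

- Duca–Nersesyan [13] and Duca–Pozzoli [14] control the phase of the state in small time.
- Beauchard and Pozzoli [5, 6] prove small-time global approximate controllability of linear equations with two or more controls.
- Beauchard, Carles and Pozzoli [1] treat the logarithmic nonlinearity in $L^2$, with $d+1$ controls on $\mathbb R^d$.
- For polynomial nonlinearities, Nersesyan proves small-time approximate controllability between nowhere vanishing states in $H^s(\mathbb T^d)$, for integers $s>d/2$ [19]. On the circle he treats all states with three controls, and obtains exact controllability with five under further assumptions [20]. See also Buffe, Duca and Robert [9].

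### New results

Let $\mathcal V$ be the Banach space of bounded uniformly continuous real functions on $\mathbb R^d$, with the supremum norm. Let $\mathcal V_L$ be its closed subset of $L$-Lipschitz functions.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal V$, depending only on $d$, such that $\mathcal G\cap\mathcal V_L$ is dense in $\mathcal V_L$ for every $L>0$ and the following holds.*

*Let $V\in\mathcal G$, and let $U,\lambda,\sigma$ be as above. Let $T,\eta>0$ and $f_0,f_1\in\Sigma$ with $\|f_0\|=\|f_1\|=1$. Then there is $\alpha\in C_c^\infty(0,T)$ such that the solution of (1) with $\psi(0)=f_0$ exists on $[0,T]$ and*

$$\|\psi(T)-f_1\|_\Sigma<\eta .$$

**Theorem 2.** *Fix $U$. There is a dense $G_\delta$ set of potentials $V$ in the real Schwartz space with the following property. Suppose $\lambda=0$ or $\sigma<2/d$. For all $T,\eta>0$ and all unit vectors $f_0,f_1\in L^2$, there is $\alpha\in C_c^\infty(0,T)$ such that the solution with $\psi(0)=f_0$ satisfies $\|\psi(T)-f_1\|<\eta$.*

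To my knowledge, three things are new.

1. These are the first global controllability results for a nonlinear Schrödinger equation with one bilinear control.
2. Theorem 1 is the first to connect arbitrary states for a power nonlinearity in dimension $d\ge2$, with any finite number of bilinear controls. It covers the cubic equation in $\mathbb R^3$ and states with vortices.
3. Small-time global controllability with one control and the usual Laplacian is new even for $\lambda=0$.

No bound is imposed on the size of the control. The potentials in Theorem 1 can be Lipschitz, as in [16], but we do not claim that they can be smooth. Smooth potentials with $\lambda\ne0$ and $\sigma\ge2/d$ are not covered.

### Method

The starting point of [16] is that the control changes the energy by the work

$$\int\dot\alpha(t)\int V|\psi|^2\,dx\,dt .$$

There this gives a cost functional, as well as the bounds and compactness needed to find minimizers. We use the fact that the work contains no derivative of $V$ or of $\psi$. A potential that oscillates rapidly in space therefore does almost no work, uniformly on bounded subsets of $\Sigma$.

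This lets one function $V$ store countably many phase profiles at different length scales, each read out by a suitable pulse (Section 3). A second work computation cancels the nonlinearity in the energy space (Section 4). An algebraic argument finishes the proof (Section 5). Theorem 2 has a separate proof (Section 6).

We borrow several other ideas.

- The effective potential $|\nabla V|^2$ is the Kapitza effect, used for control in [13].
- Lemma 4 is a corrugation in the style of Nash, Kuiper and Gromov.
- Cancelling the nonlinearity by alternating flow and phase changes appears in [20, Proposition 2.2], in the algebra $H^s(\mathbb T)$. Our estimate is different, since $\Sigma$ is not an algebra for $d\ge2$.
- Gaining time with quadratic phases is an idea of [5].

## 2. Preliminaries

Let $B_M$ be the closed ball of radius $M$ in $\Sigma$. It is compact in $L^2\cap L^{2\sigma+2}$, and the $L^2$ and $L^{2\sigma+2}$ topologies agree on it. Also $\|f\|^2\le\|f\|_\Sigma\|f\|_{\Sigma^*}$.

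Let $C_b^\infty$ denote the real smooth functions that are bounded with all their derivatives. Let $\mathcal Q$ denote the real smooth functions $w$ with $|\nabla w|\le C\langle x\rangle$. Put $w_0=|x|^2/2$ and

$$
\mathcal N(f)=\lambda|f|^{2\sigma}f,\qquad P(f)=\frac{\lambda}{\sigma+1}\int|f|^{2\sigma+2},\qquad J_w(f)=\operatorname{Im}\int\bar f\,\nabla w\cdot\nabla f .
$$

The functional $P$ is uniformly continuous on $B_M$ for the $L^2$ norm, and $\mathcal N(B_M)$ is bounded in $\Sigma^*$. For $w\in\mathcal Q$,

$$
\tfrac12\|e^{iw}f\|_\Sigma^2=\tfrac12\|f\|_\Sigma^2+J_w(f)+\tfrac12\|f\nabla w\|^2. \tag{2}
$$

One integration by parts gives

$$
|J_w(f)-J_w(g)|\le CM\|\nabla w\|_{W^{1,\infty}}\|f-g\|,\qquad f,g\in B_M. \tag{3}
$$

We measure potentials in the weak norm

$$[Z]=\sup\Big\{\Big|\int Zf\bar g\Big|:\ \|f\|_{H^1},\|g\|_{H^1}\le1\Big\}.$$

It satisfies $[Z]\le\|Z\|_\infty$, $[\partial_1Z]\le2\|Z\|_\infty$ and $\|Zf\|_{\Sigma^*}\le[Z]\|f\|_\Sigma$.

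### The Cauchy problem

Except in Section 6, a *solution* is a function in $L^\infty(0,T;\Sigma)\cap C([0,T];L^2)$ that satisfies (1) in $\Sigma^*$. The group $S(t)=e^{-it(-\Delta/2+U)}$ satisfies local-in-time Strichartz estimates, by [15]. We use the following standard consequences; see [10] and [11, Chapter 4 and §9.2].

**(C1)** Let $V\in C_b^\infty$ and let $\alpha$ be smooth. Every datum in $\Sigma$ has a maximal solution, continuous in $\Sigma$, which continues as long as its $\Sigma$ norm stays bounded. On compact subintervals of its lifespan it depends continuously on the datum in $\Sigma$. It satisfies the usual balance laws for mass, momentum and energy.

**(C2)** For bounded $V$ and $\alpha$, solutions are unique. This follows from Strichartz estimates for the difference of two solutions on short intervals, since $\mathcal N$ is Lipschitz from bounded subsets of $L^{2\sigma+2}$ to the dual space.

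We denote the flow with $\alpha=0$ by $\Phi_t$.

**Lemma 3 (work identity in a moving gauge).** *Let $\psi$ be as in (C1). Let $\theta,y,q$ be smooth functions of $t$ with values in $C_b^\infty$, such that*

$$\alpha V-\partial_t\theta+\tfrac12|\nabla\theta|^2=y+q .$$

*Then $v=e^{i\theta}\psi$ satisfies*

$$
i\partial_tv=-\tfrac12\Delta v+Uv+\mathcal N(v)+(y+q)v+i\big(\nabla\theta\cdot\nabla+\tfrac12\Delta\theta\big)v \tag{4}
$$

*and*

$$
\frac d{dt}\Big(\tfrac12\|v\|_\Sigma^2+P(v)+\int q|v|^2\Big)=\int\partial_tq\,|v|^2+J_{w_0-U-y}(v)+\mathcal R. \tag{5}
$$

*Here $|\mathcal R|\le C_M(1+\|q\|_\infty)\|\nabla\theta\|_{W^{2,\infty}}$ whenever $v\in B_M$.*

*Proof.* Equation (4) is a direct computation. With $\rho=|v|^2$, it gives

$$\partial_t\rho+\operatorname{div}\operatorname{Im}(\bar v\nabla v)=\operatorname{div}(\rho\nabla\theta).$$

This determines the derivative of $\int(w_0+q)\rho$.

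In the derivative of $\frac12\|\nabla v\|^2+P(v)$, the terms $-\frac12\Delta v+\mathcal N(v)$ contribute nothing, and the real potentials contribute $-J_{U+y+q}(v)$. Adding the contribution of the last term of (4) gives (5), with

$$
\begin{aligned}
\mathcal R=\int\Big(&\sum_{k,l}\partial_k\partial_l\theta\,\operatorname{Re}(\partial_k\bar v\,\partial_lv)+\tfrac14\nabla\Delta\theta\cdot\nabla\rho+\tfrac{\lambda\sigma}{\sigma+1}\Delta\theta\,\rho^{\sigma+1}\\
&-\rho\,x\cdot\nabla\theta+q\operatorname{div}(\rho\nabla\theta)\Big).
\end{aligned}
$$

The bound on $\mathcal R$ follows. The computation is valid at the regularity $\Sigma$ because, by (2), it is a linear combination of the balance laws for $\psi$ in (C1). ∎

### Reachability

For $f,g\in\Sigma$ and $T\ge0$, write $f\xrightarrow{T}g$ if the following holds. For every $\eta>0$ there is $\delta>0$ such that, whenever $\|f'-f\|_\Sigma<\delta$, there are $T'>0$ and $\alpha\in C_c^\infty(0,T')$ for which the solution starting at $f'$ exists on $[0,T']$ and

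$$|T'-T|<\eta,\qquad\|\psi(T')-g\|_\Sigma<\eta .$$

The definition and (C1) give three rules.

- **(R1)** If $f\xrightarrow{T_1}g$ and $g\xrightarrow{T_2}h$, then $f\xrightarrow{T_1+T_2}h$.
- **(R2)** If $f\xrightarrow{T_n}g_n$, with $T_n\to T$ and $g_n\to g$ in $\Sigma$, then $f\xrightarrow{T}g$.
- **(R3)** If $t>0$ and $\Phi_tf$ is defined, then $f\xrightarrow{t}\Phi_tf$.

## 3. A generic potential produces every phase

In this section $\phi$ denotes a real function in $C_c^\infty(\mathbb R^d)$.

**Lemma 4 (corrugation).** *Let $V_0\in C_b^\infty$ with $\|\nabla V_0\|_\infty<L$, and fix $\phi$. There are $c>0$ and $k\in\mathbb N$ such that, for every $\nu>0$, some $V_1\in C_b^\infty$ satisfies*

$$
\|V_1-V_0\|_\infty<\nu,\qquad\|\nabla V_1\|_\infty<L,\qquad\Big[\tfrac c2|\nabla V_1|^2-\phi-2\pi k\Big]<\nu .
$$

*Proof.* Fix $m$ with $\|\nabla V_0\|_\infty^2<m<L^2$. Take $k$ so large that $E=m\big(1+\phi/(2\pi k)\big)$ satisfies

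$$\|\nabla V_0\|_\infty^2<\inf E\le\sup E<L^2 .$$

Put $c=4\pi k/m$, so that $\frac c2E=\phi+2\pi k$. Define

$$\mu=E-\sum_{j\ge2}(\partial_jV_0)^2,\qquad s=\frac{\partial_1V_0}{\sqrt\mu}.$$

Then $\inf\mu>0$, $|s|<1$, and $\sqrt\mu,\,s\in C_b^\infty$.

Let $\omega_\kappa\ge0$ be a smooth 1-periodic function with integral one over a period, supported within distance $\kappa$ of $\mathbb Z$. For $|s|\le1$ set

$$\Gamma(s,y)=-1+2\int_0^{(1+s)/2}\omega_\kappa(y-y')\,dy' .$$

This function is smooth and 1-periodic in $y$. It has mean $s$ and satisfies $|\Gamma|\le1$. In each period, $\Gamma^2=1$ outside a set of measure at most $4\kappa$. Put

$$
V_1(x)=V_0(x)+\frac{\sqrt{\mu(x)}}N\int_0^{Nx_1}\big(\Gamma(s(x),y)-s(x)\big)\,dy .
$$

The integral is periodic in its upper limit, so $V_1\in C_b^\infty$. Uniformly in $x$, we have $V_1-V_0=O_\kappa(1/N)$ and

$$
|\nabla V_1|^2=E+D(x,Nx_1)+O_\kappa(1/N),\qquad D(x,y)=\mu(x)\big(\Gamma(s(x),y)^2-1\big).
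$$

Since $D\le0$, this gives $\|\nabla V_1\|_\infty<L$ for large $N$.

The mean $\bar D(x)$ of $D$ in $y$ satisfies $|\bar D|\le4\kappa L^2$. Let $D_1(x,y)=\int_0^y(D(x,y')-\bar D(x))\,dy'$, which is periodic in $y$. Then

$$
D(x,Nx_1)=\bar D(x)+\frac1N\partial_1\big(D_1(x,Nx_1)\big)-\frac1N(\partial_{x_1}D_1)(x,Nx_1).
$$

Hence $\big[|\nabla V_1|^2-E\big]\le4\kappa L^2+O_\kappa(1/N)$. Choose $\kappa$ small and then $N$ large. ∎

**Definition.** Let $V\in C_b^\infty$ and $0<\varepsilon\le1$. Let $\alpha\in C_c^\infty(0,\varepsilon)$ and $\theta\in C_c^\infty((0,\varepsilon);C_b^\infty)$. We call $(\alpha,\theta)$ an *$\varepsilon$-pulse for $(V,\phi)$* if there are

- an integer $k$,
- a nonnegative $a\in C_c^\infty(0,\varepsilon)$ with integral one, and
- functions $r,q\in C_c^\infty((0,\varepsilon);C_b^\infty)$,

such that

$$
\alpha V-\partial_t\theta+\tfrac12|\nabla\theta|^2=a(t)(\phi+2\pi k)+r+q \tag{6}
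$$

and

$$
\int_0^\varepsilon\Big((1+\|q\|_\infty)\|\nabla\theta\|_{W^{2,\infty}}+\|r\|_{W^{1,\infty}}+[\partial_tq]\Big)dt\le\varepsilon. \tag{7}
$$

This definition does not involve $U$, $\lambda$ or $\sigma$.

**Lemma 5 (pulses exist and are stable).** *Let $V_0,L,\phi$ be as in Lemma 4, and let $0<\varepsilon\le1$. There is $V_1\in C_b^\infty$, arbitrarily close to $V_0$ in $\mathcal V$ and with $\|\nabla V_1\|_\infty<L$, with the following property. For some $\delta>0$, a single pair $(\alpha,\theta)$ is an $\varepsilon$-pulse for $(V,\phi)$ for all $V\in C_b^\infty$ with $\|V-V_1\|_\infty<\delta$.*

*Proof.* Fix $a$ as in the definition. By Lemma 4, choose $V_1$ so that $W=\frac12|\nabla V_1|^2$ satisfies

$$cW=\phi+2\pi k+Z,\qquad\|\dot a\|_{L^1}[Z]\le\varepsilon/4 .$$

Divide $[0,\varepsilon]$ into $n\ge2$ equal intervals $I_j$. Choose a real smooth $\beta$ whose support in each $I_j$ lies in an interior subinterval of length $\varepsilon/n^2$, with $\int_{I_j}\beta^2=c\int_{I_j}a$. Put $\gamma(t)=\int_0^t(\beta^2-ca)$. Then $\beta,\gamma\in C_c^\infty(0,\varepsilon)$, and

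$$
\|\beta\|_{L^1}\le\sqrt{c/n},\qquad\|\gamma\|_\infty\le c\|a\|_\infty/n. \tag{8}
$$

Set $\alpha=\dot\beta$ and $\theta=\beta V_1+\gamma W$. Then (6) holds with

$$
r=\beta\gamma\,\nabla V_1\cdot\nabla W+\tfrac12\gamma^2|\nabla W|^2,\qquad q=aZ+\alpha(V-V_1).
$$

If $\delta\|\alpha\|_\infty\le1$, then $\|q\|_\infty\le\|a\|_\infty\|Z\|_\infty+1$, a bound independent of $n$. By (8), we can fix $n$ so large that, under this bound, the first two terms of (7) contribute at most $\varepsilon/2$.

Finally choose $\delta$ with $\delta\|\alpha\|_\infty\le1$ and $\delta\|\dot\alpha\|_{L^1}\le\varepsilon/4$. The last term of (7) then contributes at most $\varepsilon/2$. ∎

**Lemma 6 (a pulse imprints its phase).** *Fix $\phi$ and $R,\eta>0$. There are $\varepsilon_0,M>0$, depending only on these data and on $d,U,\lambda,\sigma$, with the following property.*

*Let $(\alpha,\theta)$ be an $\varepsilon$-pulse for $(V,\phi)$ with $\varepsilon\le\varepsilon_0$, and let $f\in B_R$. Then the solution starting at $f$ exists on $[0,\varepsilon]$, satisfies $\|e^{i\theta}\psi\|_\Sigma\le M$ there, and*

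$$
\|\psi(\varepsilon)-e^{-i\phi}f\|\le\eta,\qquad\|\psi(\varepsilon)\|_\Sigma^2\le\|e^{-i\phi}f\|_\Sigma^2+\eta. \tag{9}
$$

*Proof.* Put $\tilde\phi=\phi+2\pi k$, $A(t)=\int_0^ta$, $z(t)=e^{-iA(t)\tilde\phi}f$ and $v=e^{i\theta}\psi$. Let

$$M=1+\sup\{\|e^{-is\phi}g\|_\Sigma:\ 0\le s\le1,\ g\in B_R\}.$$

Work on any interval $[0,t^*]\subset[0,\varepsilon]$ on which $v$ exists and stays in $B_M$. All constants, and all terms $o(1)$ as $\varepsilon\to0$, depend only on the data listed in the statement.

By (7), $[q(t)]\le\varepsilon$. Multiplication by $e^{\pm iA\tilde\phi}$ is uniformly bounded on $\Sigma^*$. So (4) and (6) give

$$
\big\|\partial_t(e^{iA\tilde\phi}v)\big\|_{\Sigma^*}\le C\big(1+\|r\|_\infty+[q]+\|\nabla\theta\|_{W^{1,\infty}}\big).
$$

Integrating, we get $\|v-z\|_{\Sigma^*}\le C\varepsilon$, and therefore

$$\|v(t)-z(t)\|\le C\sqrt\varepsilon. \tag{10}$$

It follows that $P(v)=P(z)+o(1)=P(f)+o(1)$. By (3), also $J_\phi(v)=J_\phi(z)+o(1)$.

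Now integrate (5) with $y=a\tilde\phi+r$. By (7), the work $\iint\partial_tq\,|v|^2$ is $O(\varepsilon)$. So are $\int q|v|^2$ and the time integrals of $\mathcal R$ and $J_{w_0-U-r}(v)$. Since $\int a=1$, we obtain

$$
\tfrac12\|v(t)\|_\Sigma^2=\tfrac12\|f\|_\Sigma^2-\int_0^taJ_\phi(z)\,ds+o(1)=\tfrac12\|z(t)\|_\Sigma^2+o(1). \tag{11}
$$

The last equality follows from (2).

For small $\varepsilon$, (11) improves the assumed bound to $\|v\|_\Sigma\le M-\frac12$. By continuity and (C1), we may therefore take $t^*=\varepsilon$. At that time $v=\psi$ and $z=e^{-i\phi}f$. Thus (10) and (11) give (9). ∎

### The set $\mathcal G$

Call an open ball in $\mathcal V$ *$(\phi,\varepsilon)$-good* if a single pair $(\alpha,\theta)$ is an $\varepsilon$-pulse for $(V,\phi)$ for every $V\in C_b^\infty$ in the ball. Let $O(\phi,\varepsilon)$ be the union of all such balls.

The space $C_b^\infty$ is dense in $\mathcal V$. Its elements with $\|\nabla V_0\|_\infty<L$ are dense in $\mathcal V_L$. By Lemma 5, the open set $O(\phi,\varepsilon)$ is dense in $\mathcal V$, and its intersection with $\mathcal V_L$ is dense in $\mathcal V_L$.

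Choose a sequence $(\phi_j)$ dense in the real space $C_c^\infty$ for the $W^{1,\infty}$ norm, and define

$$\mathcal G=\bigcap_{j,n\ge1}O(\phi_j,1/n).$$

By Baire's theorem, $\mathcal G$ has the density properties stated in Theorem 1. **From here to the end of Section 5, fix $V\in\mathcal G$.**

**Proposition 7.** *For all $f\in\Sigma$ and $w\in\mathcal Q$, we have $f\xrightarrow{0}e^{iw}f$.*

*Proof.* First let $\phi=\phi_j$, and fix $R,\eta$. Take $\varepsilon=1/n\le\min(\varepsilon_0,\eta)$ and a good ball containing $V$, with its pair $(\alpha,\theta)$. Approximate $V$ uniformly by potentials in $C_b^\infty$ that lie in this ball.

For a datum in $B_R$, Lemma 6 bounds the corresponding solutions in $L^\infty(0,\varepsilon;\Sigma)$, because $\theta$ is fixed. The equation then bounds them in $W^{1,\infty}(0,\varepsilon;\Sigma^*)$. By the Arzelà–Ascoli theorem, a subsequence converges in $C([0,\varepsilon];L^2\cap L^{2\sigma+2})$. The limit is the solution for $V$. It satisfies (9), by weak lower semicontinuity of the $\Sigma$ norm.

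Now let $f_m\to f$ in $\Sigma$. By what we have just proved, we can steer $f_m$, in times tending to zero, to states $g_m$ with

$$g_m\to e^{-i\phi}f\ \text{ in }L^2,\qquad\limsup\|g_m\|_\Sigma\le\|e^{-i\phi}f\|_\Sigma .$$

Since $\Sigma$ is a Hilbert space, $g_m\to e^{-i\phi}f$ in $\Sigma$. The sequence $(f_m)$ was arbitrary, so $f\xrightarrow0e^{-i\phi_j}f$.

By (R2), the claim follows for all real $w\in C_c^\infty$. For $w\in\mathcal Q$, take $\zeta\in C_c^\infty$ real and equal to one on the unit ball. The gradients of $\zeta(\kappa x)w$ are bounded by $C\langle x\rangle$ uniformly for $\kappa\le1$. By dominated convergence, $e^{i\zeta(\kappa x)w}f\to e^{iw}f$ in $\Sigma$ as $\kappa\to0$. Apply (R2) again. ∎

## 4. Cancelling the trap and the nonlinearity

**Proposition 8.** *For all $f\in\Sigma$ and $T>0$, we have $f\xrightarrow{T}e^{iT\Delta/2}f$.*

*Proof.* Put $z(t)=e^{it\Delta/2}f$ and $M=1+\max_{[0,T]}\|z\|_\Sigma$. The set $z([0,T])$ is compact in $\Sigma$.

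**Step 1: a smooth substitute for the nonlinearity.** Let $\chi_\kappa=\kappa^{-d}\chi(\cdot/\kappa)$ be an even, nonnegative, smooth mollifier with compact support. Define

$$
P_\kappa(v)=\frac\lambda{\sigma+1}\int(\chi_\kappa*|v|^2)^{\sigma+1},\qquad F_\kappa(v)=\lambda\,\chi_\kappa*\big((\chi_\kappa*|v|^2)^\sigma\big).
$$

The set $\{|v|^2:v\in B_M\}$ is compact in $L^{\sigma+1}$. The map $\rho\mapsto|\rho|^\sigma$ is continuous from $L^{\sigma+1}$ to $L^{(\sigma+1)/\sigma}$. With the inequalities of Young and Hölder, this gives two facts.

(a) For fixed $\kappa$, we have $F_\kappa(v)\in C_b^\infty$. The map $F_\kappa$ is bounded and uniformly continuous from $(B_M,\|\cdot\|)$ to $W^{2,\infty}$.

(b) As $\kappa\to0$, we have $P_\kappa(v)\to P(v)$, and $F_\kappa(v)v\to\mathcal N(v)$ in $\Sigma^*$, both uniformly on $B_M$.

With $\zeta$ as above, put

$$U_\kappa=\zeta(\kappa x)U,\qquad G_\kappa(v)=F_\kappa(v)+U_\kappa,\qquad w_\kappa=w_0-U+U_\kappa .$$

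For $0<\kappa\le1$,

$$
|U-U_\kappa|\le C\langle x\rangle^2\mathbf 1_{|x|\ge1/\kappa},\qquad|\nabla w_\kappa-\nabla w_0|\le C\langle x\rangle\mathbf 1_{|x|\ge1/\kappa}. \tag{12}
$$

Along the uncontrolled flow, the continuity equation shows that $\chi_\kappa*|v|^2$ is $C^1$ in time with values in $L^{\sigma+1}$, and that $\frac d{dt}P_\kappa(v)=J_{F_\kappa(v)}(v)$. Define

$$\mathcal E_\kappa(v)=\tfrac12\|v\|_\Sigma^2+P(v)-P_\kappa(v).$$

By (5) with $\theta=y=q=0$, the uncontrolled flow satisfies

$$
\frac d{dt}\mathcal E_\kappa(v)=J_{w_\kappa}(v)-J_{G_\kappa(v)}(v). \tag{13}
$$

**Step 2: the scheme.** Let $h=T/n$ and $t_j=jh$. Start from $v(0)=f$. On $[t_{j-1},t_j)$, let $v$ follow the uncontrolled flow. At $t_j$, set

$$v(t_j)=e^{ihG_\kappa(v_j)}v_j,\qquad v_j=v(t_j-).$$

Work on any interval $[0,t^*]\subset[0,T]$ on which $v$ is defined and stays in $B_M$. Below, $o(1)$ denotes a quantity whose size tends to zero when first $n\to\infty$ and then $\kappa\to0$, uniformly in $t\le t^*$ and in $t^*$.

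Each jump has size $O_\kappa(h)$ in $\Sigma$. Between jumps, $\|\partial_tv\|_{\Sigma^*}\le C$, so $v$ varies by at most $C\sqrt h$ in $L^2$. By (a) and (3), for fixed $\kappa$ the maps

$$v\mapsto J_{G_\kappa(v)}(v)\in\mathbb R,\qquad v\mapsto G_\kappa(v)v\in L^2 \tag{14}$$

are uniformly continuous on the compact space $(B_M,\|\cdot\|)$.

**Step 3: the work.** A jump leaves $P$ and $P_\kappa$ unchanged. By (2), it changes $\mathcal E_\kappa$ by

$$hJ_{G_\kappa(v_j)}(v_j)+O_\kappa(h^2).$$

By the uniform continuity in (14), these changes cancel the time integral of the last term of (13), up to $o(1)$. Using (b), we obtain

$$
\tfrac12\|v(t)\|_\Sigma^2=\tfrac12\|f\|_\Sigma^2+\int_0^tJ_{w_\kappa}(v)\,ds+o(1). \tag{15}
$$

The free solution satisfies

$$
\tfrac12\|z(t)\|_\Sigma^2=\tfrac12\|f\|_\Sigma^2+\int_0^tJ_{w_0}(z)\,ds. \tag{16}
$$

**Step 4: weak convergence.** Put $u=v-z$. Duhamel's formula reads

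$$
u(t)=-i\int_0^te^{i(t-s)\Delta/2}\big(Uv+\mathcal N(v)\big)ds+\sum_{0<t_j\le t}e^{i(t-t_j)\Delta/2}\big(e^{ihG_\kappa(v_j)}-1\big)v_j .
$$

Up to $O_\kappa(h)$ in $L^2$, the sum is a Riemann sum for $i\int_0^te^{i(t-s)\Delta/2}G_\kappa(v)v\,ds$. The second map in (14) is uniformly continuous with compact range. So the sum and the integral differ by $o(1)$ in $L^2$. By (b),

$$
u(t)=-i\int_0^te^{i(t-s)\Delta/2}(U-U_\kappa)v\,ds+o(1)\quad\text{in }\Sigma^*.
$$

Pair this with a fixed $g\in\Sigma$. By (12), the integral contributes at most

$$CTM\sup_{|s|\le T}\big\|\langle x\rangle e^{is\Delta/2}g\big\|_{L^2(|x|\ge1/\kappa)}=o(1).$$

Now $u$ is bounded in $\Sigma$, and $\Sigma$ is dense in $\Sigma^*$. Hence the pairing of $u(t)$ with $g$ is $o(1)$ uniformly for $g$ in any fixed compact subset of $\Sigma^*$.

**Step 5: strong convergence.** Step 4 and the compactness of $z([0,T])$ give

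$$\|v\|_\Sigma^2=\|z\|_\Sigma^2+\|u\|_\Sigma^2+o(1).$$

Next expand $J_{w_\kappa}(z+u)$. In each term that contains $z$, we may replace $w_\kappa$ by $w_0$ at a cost $o(1)$, by (12) and the same compactness. The cross terms are then $o(1)$ by Step 4. Thus

$$J_{w_\kappa}(v)=J_{w_0}(z)+J_{w_\kappa}(u)+o(1).$$

Subtracting (16) from (15) gives

$$\|u(t)\|_\Sigma^2\le C\int_0^t\|u\|_\Sigma^2\,ds+o(1),$$

with $C$ independent of $\kappa$ and $n$. By Gronwall's inequality, $\|u(t)\|_\Sigma=o(1)$.

For $\kappa$ small and then $n$ large, the assumed bound therefore improves to $\|v\|_\Sigma\le M-\frac12$, and each jump is smaller than $\frac14$. By (C1), the scheme is defined on all of $[0,T]$ and stays in $B_M$.

Proposition 7, (R1) and (R3) give $f\xrightarrow{T}v(T)$. Since $v(T)$ can be made arbitrarily close to $z(T)$ in $\Sigma$, (R2) completes the proof. ∎

## 5. Proof of Theorem 1

Let $\mathcal M$ be the set of bounded linear operators $\Lambda$ on $\Sigma$ such that $f\xrightarrow0\Lambda f$ for all $f$. By (R1) and (R2), it is closed under products and under strong limits of sequences. It contains $e^{iw(x)}$ for every $w\in\mathcal Q$.

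**Step 1: Fourier multipliers.** Let $p=-i\nabla$. For $t>0$, the formula for the free kernel gives

$$
\mathcal F_tf(x):=e^{i\pi d/4}e^{-i|x|^2/2t}e^{it\Delta/2}\big(e^{-i|\cdot|^2/2t}f\big)(x)=(2\pi t)^{-d/2}\int e^{-ix\cdot y/t}f(y)\,dy .
$$

Propositions 7 and 8 give $f\xrightarrow t\mathcal F_tf$. Also $\mathcal F_t^4=I$, and for $w\in C_b^\infty$,

$$e^{iw(p)}=\mathcal F_t^3\,e^{iw(x/t)}\mathcal F_t .$$

Hence $f\xrightarrow{4t}e^{iw(p)}f$ for every $t>0$. By (R2), $e^{iw(p)}\in\mathcal M$.

**Step 2: Weyl operators.** Let $\mathfrak m$ be the set of bounded operators $K$ on $\Sigma$ with $e^{isK}\in\mathcal M$ for all real $s$. By the Lie product formula, $\mathfrak m$ is a real vector space. It is closed under strong limits of sequences, by the uniform boundedness principle and the exponential series. It contains $w(x)$ and $w(p)$ for all $w\in C_b^\infty$.

For $\xi,b\in\mathbb R^d$, define

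$$\mathsf W(\xi,b)f(x)=e^{i\xi\cdot(x+b/2)}f(x+b).$$

We claim that

$$
c\,\mathsf W(\xi,b)+\bar c\,\mathsf W(-\xi,-b)\in\mathfrak m\qquad\text{for all }c\in\mathbb C. \tag{17}
$$

If $b=0$ or $\xi=0$, this operator has the form $w(x)$ or $w(p)$. If $b\ne0$, choose a real symmetric matrix $H$ with $Hb=\xi$, and put $Q(x)=\frac12x\cdot Hx$. Then $e^{\pm iQ}\in\mathcal M$ and

$$e^{-iQ}\,\mathsf W(0,\pm b)\,e^{iQ}=\mathsf W(\pm\xi,\pm b).$$

This reduces (17) to the case $\xi=0$.

**Step 3: reflections.** For $u\in\Sigma$, put $\Pi_uf=(\int f\bar u)\,u$. If $u$ is a Schwartz function, Fourier inversion gives the Weyl–Moyal formula

$$
\Pi_u=\iint c(\xi,b)\,\mathsf W(\xi,b)\,d\xi\,db,\qquad c(\xi,b)=(2\pi)^{-d}\int e^{-i\xi\cdot y}\,u(y-\tfrac b2)\,\bar u(y+\tfrac b2)\,dy .
$$

Here $c$ is a Schwartz function and $c(-\xi,-b)=\overline{c(\xi,b)}$. On $\Sigma$, the family $\mathsf W(\xi,b)$ is strongly continuous, with norm $O(1+|\xi|+|b|)$. So $\Pi_u$ is a strong limit of symmetric Riemann sums, which are finite sums of operators (17).

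Thus $\Pi_u\in\mathfrak m$ for Schwartz $u$, and by density for every $u\in\Sigma$. In particular,

$$I-2\Pi_u=e^{i\pi\Pi_u}\in\mathcal M\qquad\text{whenever }\|u\|=1 .$$

Let $f,g\in\Sigma$ with $\|f\|=\|g\|=1$. Choose $\vartheta\in\mathbb R$ so that $\int e^{i\vartheta}f\bar g$ is real. Either $e^{i\vartheta}f=g$, or the reflection $I-2\Pi_u$ with

$$u=\frac{e^{i\vartheta}f-g}{\|e^{i\vartheta}f-g\|}$$

maps $e^{i\vartheta}f$ to $g$. In both cases $f\xrightarrow0g$. Combined with Proposition 8, this gives $f\xrightarrow tg$ for every $t\ge0$ and all such $f,g$.

**Step 4: the prescribed time.** Choose $s\in(0,T)$ so small that $g=\Phi_{-s}f_1$ is defined. Since $f_0\xrightarrow{T-s}g$, we can steer $f_0$ to a state $g'$ arbitrarily close to $g$, in a time $T'$ arbitrarily close to $T-s$. Set $\alpha=0$ on $[T',T]$. By (C1), the final state $\Phi_{T-T'}g'$ is defined and is arbitrarily close to $f_1$ in $\Sigma$. ∎

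## 6. Proof of Theorem 2

Here we store the phase profiles far from the origin, where they can be smooth. We first treat the linear equation.

**Lemma 9.** *Let $u,\Theta\in C_c^\infty$, with $\Theta$ real. As $t\to0$ from either side:*

1. $\|(S(t)-e^{it\Delta/2})e^{i\Theta/t}u\|=O(|t|)$.
2. *The measure $|S(t)e^{i\Theta/t}u|^2dx$ converges narrowly to the image of $|u|^2dx$ under $x\mapsto x+\nabla\Theta(x)$.*

*Proof.* We have

$$x\,e^{is\Delta/2}e^{i\Theta/t}=e^{is\Delta/2}e^{i\Theta/t}\Big(x+\frac st\nabla\Theta+sp\Big).$$

Applying this twice bounds $\|\langle x\rangle^2e^{is\Delta/2}e^{i\Theta/t}u\|$ uniformly for $|s|\le|t|\le1$. Duhamel's formula gives the first claim.

Next, $e^{-it\Delta/2}e^{i\xi\cdot x}e^{it\Delta/2}=\mathsf W(\xi,t\xi)$. Hence

$$
\int e^{i\xi\cdot x}\big|e^{it\Delta/2}e^{i\Theta/t}u\big|^2dx=\int e^{i\xi\cdot(x+t\xi/2)+i(\Theta(x+t\xi)-\Theta(x))/t}\,u(x+t\xi)\,\bar u(x)\,dx .
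$$

This tends to $\int e^{i\xi\cdot(x+\nabla\Theta)}|u|^2$. Lévy's continuity theorem and the first claim give the second. ∎

**Lemma 10.** *Let $f,g\in C_c^\infty$ be unit vectors and let $\eta>0$. Consider the real Schwartz functions $V$ such that*

$$
\big\|e^{ic_4V}S(t_3)e^{ic_3V}S(t_2)e^{ic_2V}S(t_1)e^{ic_1V}f-g\big\|<\eta \tag{18}
$$

*for some $c_j\in\mathbb R$ and $t_j\in(0,\eta)$. They form an open dense set.*

*Proof.* Openness is clear. For density, it suffices to approximate those real $V_0\in C_c^\infty$ for which $\nabla V_0\ne0$ almost everywhere on $\operatorname{supp}f\cup\operatorname{supp}g$. Such functions are dense. Indeed, given a real function in $C_c^\infty$, add $\xi\cdot x$ times a cutoff equal to one near these supports; all but countably many $\xi$ will do.

Let the ball $\{|x|<R\}$ contain the supports of $V_0$, $f$ and $g$. Fix $0<\delta<\min(\eta,1)/14$.

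**Step 1: leaving the ball.** As $s\to\infty$, we have $|x+s\nabla V_0(x)|\to\infty$ almost everywhere on both supports. Apply Lemma 9 with $\Theta=sV_0$, first to $f$, and then to $g$ with negative $t$. We obtain $c_1,c_4\in\mathbb R$, times $t_1,t_3\in(0,\eta)$ and radii $R<R_1<R_2$ with the following property. The states

$$f'=S(t_1)e^{ic_1V_0}f,\qquad g'=S(-t_3)e^{-ic_4V_0}g$$

have $L^2$ norm less than $\delta$ outside $\Omega_1=\{R<|x|<R_1\}$ and $\Omega_2=\{R_1<|x|<R_2\}$, respectively.

**Step 2: cutting into equal masses.** A nonnegative unit vector of $L^2(\Omega_i)$ can be approximated, for all large $n$, by a function

$$n^{-1/2}\sum_{k=1}^n|Q_{i,k}|^{-1/2}\mathbf 1_{Q_{i,k}},$$

where the $Q_{i,k}\subset\Omega_i$ are disjoint open cubes parallel to the axes.

To see this, first approximate it by a step function of unit norm on finitely many disjoint cubes compactly contained in $\Omega_i$. Pack each cube on which the value is $b>0$ with cubes of volume $1/(nb^2)$. This uses $n-o(n)$ cubes, and at most $n$. Put the remaining $o(n)$ cubes anywhere in the unused part of $\Omega_i$.

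Now replace each indicator by a rescaled copy of one nonnegative function in $C_c^\infty((0,1)^d)$ that is close to $1$ in $L^2$. We get nonnegative functions $u_i=\sum_ku_{i,k}\in C_c^\infty(\Omega_i)$ with

$$\big\||f'|-u_1\big\|\le3\delta,\qquad\big\||g'|-u_2\big\|\le3\delta .$$

Moreover $u_{2,k}(\ell_kx+b_k)=\ell_k^{-d/2}u_{1,k}(x)$, where $\ell_k>0$ and $x\mapsto\ell_kx+b_k$ maps $Q_{1,k}$ onto $Q_{2,k}$.

**Step 3: transport.** Choose a real $\Theta\in C_c^\infty(\Omega_1)$ equal to $\frac12(\ell_k-1)|x|^2+b_k\cdot x$ on $\operatorname{supp}u_{1,k}$, for each $k$. Completing the square in the free kernel gives

$$\big|e^{it\Delta/2}e^{i\Theta/t}u_{1,k}\big|=\big|e^{i\ell_kt\Delta/2}u_{2,k}\big|.$$

The right side tends to $u_{2,k}$ in $L^2$, and the $u_{2,k}$ have disjoint supports. By Lemma 9, we can fix $t_2\in(0,\eta)$ so that $\tilde u=S(t_2)e^{i\Theta/t_2}u_1$ satisfies $\||\tilde u|-u_2\|\le\delta$.

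Every real measurable function on $\Omega_i$ is an almost everywhere limit of functions in $C_c^\infty(\Omega_i)$. So there are real $\vartheta\in C_c^\infty(\Omega_1)$ and $\vartheta',\vartheta''\in C_c^\infty(\Omega_2)$ with

$$
\|e^{i\vartheta}f'-u_1\|\le4\delta,\qquad\|e^{i\vartheta'}\tilde u-u_2\|\le2\delta,\qquad\|e^{i\vartheta''}g'-u_2\|\le4\delta .
$$

With $\theta_1=\vartheta+\Theta/t_2$ and $\theta_2=\vartheta'-\vartheta''$, we obtain

$$\|S(t_2)e^{i\theta_1}f'-e^{-i\theta_2}g'\|\le10\delta .$$

**Step 4: the potential.** For any $\varepsilon>0$, set

$$V=V_0+\varepsilon(\theta_1+\theta_2),\qquad c_2=c_3=1/\varepsilon .$$

On the supports of $f$ and $g$ we have $V=V_0$. So the left side of (18) equals $\|S(t_2)e^{iV/\varepsilon}f'-e^{-iV/\varepsilon}g'\|$.

On $\Omega_i$ we have $V/\varepsilon=\theta_i$. By Steps 1 and 3, this norm is at most $10\delta+2\delta+2\delta<\eta$. Finally, $V\to V_0$ in the Schwartz space as $\varepsilon\to0$. ∎

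*Proof of Theorem 2.* Intersect the sets of Lemma 10 over $\eta=1/n$ and over a countable family of pairs $(f,g)$ that is dense among pairs of unit vectors. This gives a dense $G_\delta$ set. For $V$ in this set, unitarity shows that (18) can be achieved for all unit vectors $f,g\in L^2$ and all $\eta>0$.

Each factor $e^{icV}$ is a strong limit of linear propagators. Indeed, take $a\in C_c^\infty(0,1)$ with integral one and $A(s)=\int_0^sa$. Use the control $\alpha(t)=-ch^{-1}a(t/h)$ on $[0,h]$. For Schwartz $u$, the function $e^{icA(t/h)V}u$ solves the linear equation up to an error bounded in $L^2$ uniformly in $h$. The error at time $h$ is therefore $O(h)$. This proves controllability in arbitrarily short time when $\lambda=0$.

Now let $\sigma<2/d$. Then (1) is globally well posed in $L^2$, in the usual Strichartz class, and conserves mass [10, 11]. Put $r_0=2\sigma+2$ and $q_0=(4\sigma+4)/(d\sigma)$. On an interval of length $\tau\le1$, Hölder's inequality gives

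$$\|\mathcal N(\psi)\|_{L^{q_0'}L^{r_0'}}\le|\lambda|\,\tau^{1-d\sigma/2}\|\psi\|_{L^{q_0}L^{r_0}}^{2\sigma+1}.$$

Suppose $\|\alpha\|_{L^1}\|V\|_\infty\le K$ on this interval. By Strichartz estimates, the nonlinear and linear solutions with the same unit datum then differ by at most $C_K\tau^{1-d\sigma/2}$ in $L^2$.

Apply this separately to the seven factors in (18). The errors add, because the linear propagators are unitary. The three uncontrolled intervals have $K=0$ and contribute at most $3C_0\eta^{1-d\sigma/2}$. The four pulses have $K$ independent of $h$, so their errors vanish as $h\to0$. Thus any unit vector can be steered arbitrarily close to any other in arbitrarily short time.

To reach $f_1$ at the prescribed time $T$, steer $f_0$ close to $\Phi_{-T}f_1$ in a very short time, and then set $\alpha=0$. Continuity of the flow in $L^2$ completes the proof. ∎
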